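\documentclass[10pt,a4paper]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\sinf}{\sigma_{\mathrm{inf}}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\mach}{\mathcal{M}}

\begin{document}

\title[The spectral gap problem in local dimension eight]{The spectral gap problem is undecidable for frustration-free spin chains of local dimension eight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
No algorithm decides whether a translation-invariant quantum spin system has a spectral gap. However, the known examples have enormous local dimension, and the one-dimensional ones rely on frustration. We prove that the problem is undecidable for frustration-free nearest-neighbour chains of local dimension eight, with open or periodic boundary conditions. This holds under the promise that the chain either has a uniform gap or has a spectrum that fills $[0,\infty)$ in the thermodynamic limit. With a ninth state per site and a boundary field, the ground state is also unique. We then classify the frustration-free problem sharply in the Solvability Complexity Index (SCI) hierarchy: it is $\Sigma_1$-complete in every local dimension $d\geq8$. The proof identifies the gap of the chain with injection moduli of truncations of banded matrices, and encodes the halting problem in these moduli using only two $4\times4$ matrices.
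\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Whether a many-body Hamiltonian keeps a gap above its ground state energy as the system grows is a basic question of quantum physics. Cubitt, P\'erez-Garc\'ia and Wolf showed that it is undecidable for translation-invariant nearest-neighbour interactions on the square lattice \cite{CPW}. Bausch, Cubitt, Lucia and P\'erez-Garc\'ia extended this to chains \cite{BCLP}. In both constructions each site stores the control states of several Turing machines, so the local dimension is far beyond that of any model studied in practice. At the other extreme, Bravyi and Gosset gave a complete criterion for frustration-free chains of qubits \cite{BG}. The territory between these results is the subject of the following question, whose first part is raised in \cite{CPW,BCLP}:

\begin{quote}
\emph{Does undecidability of the spectral gap persist when the local dimension is small? Does it persist for frustration-free chains, the class in which gaps are best understood?}
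\end{quote}

We show that both answers are yes, for one and the same family of chains. There are three reasons to study this question.

\begin{itemize}
\item[(I)] \emph{The threshold dimension.} We find that three qubits per site suffice. The least local dimension at which the frustration-free problem is undecidable therefore lies between $3$ and $8$.
\item[(II)] \emph{The role of frustration.} The earlier proof for chains lets competing terms change the ground state energy density when a machine halts. In a frustration-free chain the ground state energy is always zero, so a different mechanism is needed.
\item[(III)] \emph{Computer-assisted proofs of gaps.} Finite-size criteria reduce the gap of a frustration-free chain to a finite calculation. Some such calculation succeeds for every gapped chain, but we show that its size has no computable bound.
\end{itemize}

The method comes from single-operator spectral computation. Colbrook and Hansen \cite{CH} compute spectra through the injection modulus, that is, the smallest singular value, of truncations that keep all the non-zero rows of the chosen columns. They prove impossibility results with an adversary who alters the matrix entries that an algorithm has not yet read. A spin chain is specified by one finite matrix, so there are no unread entries. We instead build all of the adversary's choices into the chain as conserved quantum numbers. Each choice is a binary word $w$, which determines a truncation $Q_w$ of a banded matrix, and the gap of the chain is comparable to $\inf_w\sinf(Q_w)^2$. We arrange for this infimum to be positive exactly when a given machine halts. Table \ref{tab} lists the results.

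\begin{table}[h]
\centering
\begin{tabular}{|p{7.6cm}|p{3.5cm}|l|}
\hline
\textbf{Problem} & \textbf{Classification} & \textbf{Theorem}\\
\hline\hline
Gap of open or periodic frustration-free chains, $d\geq8$, with dense spectrum in the gapless case. & Undecidable & \ref{thm:main}\\
\hline
The same for open chains with a boundary field and a unique product ground state, $d=9$. & Undecidable & \ref{thm:unique}\\
\hline
Gap of open frustration-free chains of projections, $d\geq8$. & $\in\Sigma_1^A$, $\notin\Delta_1^A$ & \ref{thm:class}\\
\hline
Existence of a bounded orbit of a given vector under two $4\times4$ rational matrices. & Undecidable & \ref{thm:matrix}\\
\hline
\end{tabular}
\vspace{2mm}
\caption{The results of this paper. The local dimension is denoted by $d$.}
\label{tab}
\end{table}

We recall the relevant part of the SCI hierarchy in \S\ref{sec:sci}, state the theorems in \S\ref{sec:results}, and compare them with the literature in \S\ref{sec:previous}. The proofs occupy \S\ref{sec:prelim}--\S\ref{sec:class}. Their only non-elementary input is the undecidability of halting for two-counter machines.

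\section{Classifications in the SCI Hierarchy}\label{sec:sci}

The SCI hierarchy \cite{Hansen,BCHNS,CH} sorts computational problems by the number of limits they require and by the kind of error control they allow. We only need its lowest levels, for decision problems $\Xi:\Omega\to\{0,1\}$ whose inputs are finite lists of rational numbers. Algorithms are Turing machines.

\begin{itemize}
\item[(i)] $\{\Xi,\Omega\}\in\Delta_1^A$ if an algorithm computes $\Xi$.
\item[(ii)] $\{\Xi,\Omega\}\in\Sigma_1^A$ if an algorithm computes values $\Gamma_k(\omega)\in\{0,1\}$ that are non-decreasing in $k$ and converge to $\Xi(\omega)$. In this case every answer ``Yes'' has a finite certificate.
\end{itemize}

A problem in $\Sigma_1^A$ is \emph{$\Sigma_1$-complete} if the halting problem has a many-one reduction to it. Such a problem is not in $\Delta_1^A$.

\begin{remark}[The model of computation]
The lower bounds of \cite{CH} hold for general algorithms, which are restricted only in how much of the input they read. Our inputs can be read in full, so our lower bounds are necessarily statements about Turing machines.
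\end{remark}

\section{Main Results}\label{sec:results}

\subsection{The set-up}
An \emph{interaction} of local dimension $d$ is a positive semidefinite operator $h$ on $\C^d\otimes\C^d$. It defines the open and periodic chains
\[
H_n=\sum_{i=1}^{n-1}h_{i,i+1}\quad(n\geq2),\qquad H_n^{\mathrm{per}}=H_n+h_{n,1}\quad(n\geq3)
\]
on $(\C^d)^{\otimes n}$. A chain is \emph{frustration-free} if it has a non-trivial kernel for every $n$. For a matrix $A\geq0$, let $\gamma(A)$ be its least non-zero eigenvalue, with $\gamma(0)=\infty$.

\begin{definition}
Let $\{A_n\}$ be positive semidefinite matrices with non-trivial kernels. The sequence is \emph{gapped} if $\inf_n\gamma(A_n)>0$. It is \emph{strongly gapless} if, for all $T,\theta>0$ and all sufficiently large $n$, every point of $[0,T]$ lies within $\theta$ of $\Sp(A_n)$.
\end{definition}

A strongly gapless sequence has $\gamma(A_n)\to0$. The stronger requirement follows \cite{CPW}. It excludes gaps that close only through the splitting of a few nearly degenerate ground states.

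\subsection{Undecidability in small local dimension}
Two-counter machines are recalled in \S\ref{sec:prelim}. We always start them with both counters equal to zero.

\begin{theorem}[Frustration-free chains]\label{thm:main}
Let $d\geq8$. There is an algorithm that takes a two-counter machine $\mach$ and returns an interaction $h$ of local dimension $d$ with rational entries, such that $0\leq h\leq2I$ and $h(e_1\otimes e_1)=0$, and such that the following hold.
\begin{enumerate}
\item If $\mach$ halts, then $\{H_n\}$ and $\{H_n^{\mathrm{per}}\}$ are gapped.
\item If $\mach$ does not halt, then $\{H_n\}$ and $\{H_n^{\mathrm{per}}\}$ are strongly gapless.
\end{enumerate}
In particular, the spectral gap problem for frustration-free chains of local dimension $d$ is undecidable, for either boundary condition.
\end{theorem}

The ground spaces in Theorem \ref{thm:main} are degenerate, as is usual for frustration-free chains. The definition of a gapped system in \cite{CPW,BCLP} also asks for a unique ground state. One further state per site achieves this. For a basis vector $o\in\C^d$, let $q=I-|o\rangle\langle o|$ and define
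\begin{equation}\label{eq:pin}
H_n^{\mathrm{pin}}=H_n+q_1+q_n=\sum_{i=1}^{n-1}(h-q\otimes I-I\otimes q)_{i,i+1}+\sum_{i=1}^n2q_i .
\end{equation}
The second expression has the translation-invariant form used in \cite{BCLP}, with one two-site term and one on-site term.

\begin{theorem}[Unique ground state]\label{thm:unique}
For $d=9$, there is a basis vector $o$ such that the interaction in Theorem \ref{thm:main} satisfies $\ker H_n^{\mathrm{pin}}=\C\,o^{\otimes n}$ for all $n$. The sequence $\{H_n^{\mathrm{pin}}\}$ is gapped if $\mach$ halts and is strongly gapless otherwise.
\end{theorem}

\subsection{The classification}
Let $\Omega_d$ be the set of orthogonal projections $h$ on $\C^d\otimes\C^d$ with rational entries and $h(e_1\otimes e_1)=0$. Their chains are frustration-free. Define
\[
\Xi_{\mathrm{gap}}:\Omega_d\ni h\mapsto\text{``Is $\{H_n\}$ gapped?''}
\]

\begin{theorem}[Sharp classification]\label{thm:class}
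For every $d\geq8$,
\[
\Delta_1^A\not\owns\{\Xi_{\mathrm{gap}},\Omega_d\}\in\Sigma_1^A,
\]
and the problem is $\Sigma_1$-complete. Moreover, no computable function $f:\Omega_d\to\mathbb{Q}_{>0}$ satisfies $\inf_n\gamma(H_n)\geq f(h)$ for all gapped $h\in\Omega_d$.
\end{theorem}

The inclusion in $\Sigma_1^A$ is a consequence of Knabe's argument \cite{Knabe}. The new part is the lower bound.

\begin{remark}[What is not claimed]
The gapped instances in \cite{CPW,BCLP} have gap at least $1$. Here the gap is positive but can be extremely small. Theorem \ref{thm:class} and its proof show that this is unavoidable for frustration-free open chains, since a known lower bound makes the problem decidable. The dimensions $3\leq d\leq7$ remain open.
\end{remark}

\subsection{Products of two matrices}
The local dimension is small because of the following result, which we prove in a quantitative form in Proposition \ref{prop:matrix}.

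\begin{theorem}[Bounded orbits]\label{thm:matrix}
Given $B_0,B_1\in\mathbb{Q}^{4\times4}$ and $v\in\mathbb{Q}^4$, it is undecidable whether there is a sequence $s_0,s_1,\ldots\in\{0,1\}$ with $\sup_m|B_{s_{m-1}}\cdots B_{s_0}v|<\infty$.
\end{theorem}

\section{Connection to Previous Work}\label{sec:previous}

\textbf{The SCI hierarchy:} The hierarchy originates in \cite{Hansen,BCHNS}. The use of injection moduli of rectangular truncations, on which \S\ref{sec:chains} is modelled, is taken from \cite{CH}. That paper places the gap problem for a single infinite matrix in $\Sigma_2^A\setminus\Delta_2^G$ and does not treat many-body systems. Recent developments include the classification of spectral types of Schr\"odinger operators \cite{CC} and localisation of pseudospectra on discrete groups \cite{CLS}.

\textbf{Undecidability in many-body physics:} The closest results are \cite{CPW,BCLP}; see \cite{Review} for a survey. In two spatial dimensions, undecidability of the gap is also known for parent Hamiltonians of projected entangled pair states, which are frustration-free \cite{Scarpa}. For the different question of the complexity of the ground state energy, the local dimension of hard translation-invariant chains was reduced to about $40$ in \cite{BCO}. To our knowledge, undecidability of the gap was not previously known for frustration-free chains, or for chains of any comparably small local dimension.

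\textbf{Gap criteria:} Finite-size criteria go back to Knabe \cite{Knabe}, and versions for open boundaries were developed by Lemm and Mozgunov \cite{LM}. The case $d=2$ is classified in \cite{BG}.

\textbf{Borrowed techniques:} Several standard ideas enter the proofs.
\begin{itemize}
\item[(i)] \emph{Hamiltonians.} Labelling tape symbols by their side of a moving head, and penalising illegal neighbours, is standard in history-state constructions \cite{AGIK,GI}. So is the identity \eqref{eq:pin}. Sums of arbitrarily small excitations also produce the spectrum $[0,\infty)$ of uncle Hamiltonians \cite{Uncle}.
\item[(ii)] \emph{Matrices.} Encoding words in triangular matrices is due to Paterson \cite{Paterson}, and infinite words are used in this way in \cite{BC}. The usual source of such encodings is the infinite Post correspondence problem, which is undecidable for eight pairs of words \cite{DL}. Eight letters would already cost us sixteen tape states, so we use a different encoding with two letters. The link between invertibility of difference operators and absence of bounded orbits belongs to the theory of exponential dichotomies \cite{Coppel}.
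\item[(iii)] \emph{Tag systems.} The arithmetic coding of counter machines follows Minsky and Conway \cite{Minsky,Conway}, and tag systems simulate such maps in \cite{DeMol}. Storing a whole table of rules in one word, with the alignment selecting the rule, is an idea of Neary \cite{Neary}.
\end{itemize}

\section{Mathematical Preliminaries}\label{sec:prelim}

All vector norms are Euclidean. The \emph{injection modulus} of a matrix $Q$ is
\[
\sinf(Q)=\min_{|\varphi|=1}|Q\varphi|.
\]
It does not decrease when $Q$ is restricted to a subspace. If $Q$ is injective, then $\gamma(QQ^*)=\sinf(Q)^2$. If $0\leq A\leq B\leq cA$, then $A$ and $B$ have the same kernel, and
\begin{equation}\label{eq:compare}
\gamma(A)\leq\gamma(B)\leq c\,\gamma(A).
\end{equation}

A \emph{two-counter machine} has finitely many states, including a starting state and a halting state, and two counters with values in $\mathbb{Z}_{\geq0}$. Each non-halting state carries an instruction of one of two kinds. The first kind increments a specified counter and moves to a specified state. The second kind moves to one specified state if a specified counter is zero, and otherwise decrements that counter and moves to another. The halting problem for Turing machines has a many-one reduction to the halting problem for these machines started from zero counters \cite[Chapter 14]{Minsky}.

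\section{Proof of the Theorem on Products of Two Matrices}\label{sec:matrices}

Given $B_0,B_1\in\mathbb{Q}^{4\times4}$, $v\in\mathbb{Q}^4$ and a binary word $w=s_0\ldots s_{m-1}$, possibly empty, define
\begin{equation}\label{eq:F}
F(w)=2^{-m}\,\big(B_{s_{m-1}}\cdots B_{s_0}v\big)_4 .
\end{equation}

\begin{proposition}\label{prop:matrix}
From a two-counter machine $\mach$ one can compute rational matrices and a rational vector
\begin{equation}\label{eq:blocks}
B_a=\begin{pmatrix}C_a&0\\c_a^T&2\end{pmatrix}\quad(a=0,1),\qquad v=\begin{pmatrix}y^*\\x^*\end{pmatrix},
\end{equation}
with $C_a\in\mathbb{Q}^{3\times3}$, $\|C_a\|\leq1/2$, $|c_a|\leq4$, $1\leq|y^*|\leq\sqrt2$ and $|v|\leq2$, such that the following hold.
\begin{enumerate}
\item $0<|F(w)|\leq3$ for every word $w$.
\item If $\mach$ halts, then $\inf_w|F(w)|>0$.
\item If $\mach$ does not halt, then there is a binary sequence $s^*$ with $|F(s_0^*\ldots s^*_{m-1})|\leq3\cdot4^{-m}$ for all $m$.
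\end{enumerate}
\end{proposition}

We pass from the machine to a tag system, from there to an equation for a binary sequence, and finally to matrices.

\subsection{A periodic tag system}
Let $\mathcal{A}=\{\mathtt{a},\mathtt{e},\mathtt{y},\mathtt{z},\mathtt{b},\mathtt{h}\}$. A \emph{periodic tag system} consists of a period $M$, a word $\alpha_r(\sigma)$ over $\mathcal{A}$ for each $r\in\{0,\ldots,M-1\}$ and $\sigma\in\mathcal{A}$, and an initial word. Its \emph{trace} $\xi_0\xi_1\ldots$ is built as follows. Begin with the initial word. For $k=0,1,\ldots$, as long as the letter $\xi_k$ exists, \emph{read} it by appending $\alpha_{k\bmod M}(\xi_k)$. We call $k\bmod M$ the \emph{phase} of $\xi_k$.

\begin{lemma}\label{lem:tag}
From $\mach$ one can compute a periodic tag system whose initial word does not contain $\mathtt{h}$, and whose trace contains $\mathtt{h}$ if and only if $\mach$ halts.
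\end{lemma}

\begin{proof}
Assign distinct primes $p_i\geq5$ to the states, with $p_*$ assigned to the halting state, and let $M=6\prod_ip_i$. Code the configuration with state $i$ and counter values $j,j'$ by $\nu=p_i2^j3^{j'}$. The residue $r=\nu\bmod M$ determines the state and which counters vanish. Hence a step from a non-halting state multiplies $\nu$ by a positive rational $\rho_r$ that depends only on $r$. The denominator of $\rho_r$ divides both $M$ and $r$. Set $\rho_r=1$ for the residues that do not arise in this way.

Writing $r'=(r-1)\bmod M$, and $\varnothing$ for the empty word, define
\begin{align*}
\alpha_r(\mathtt{a})&=\begin{cases}\mathtt{y}\mathtt{b}^{M-1},&r=M-1,\\ \varnothing,&\text{otherwise},\end{cases}&
\alpha_r(\mathtt{e})&=\begin{cases}\mathtt{h},&p_*\mid r,\\ \mathtt{z}\mathtt{b}^{(-r-2)\bmod M},&\text{otherwise},\end{cases}\\
\alpha_r(\mathtt{y})&=\mathtt{a}^{M\rho_{r'}},&
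\alpha_r(\mathtt{z})&=\mathtt{a}^{r'\rho_{r'}}\mathtt{e},
\end{align*}
and $\alpha_r(\mathtt{b})=\alpha_r(\mathtt{h})=\varnothing$. The initial word is $\mathtt{a}^{\nu_0}\mathtt{e}$, where $\nu_0$ codes the starting configuration.

Suppose that the unread part of the trace is $\mathtt{a}^\nu\mathtt{e}$, that it begins at phase $0$, and that $\nu$ codes a configuration. Then $\mathtt{e}$ is read at phase $r=\nu\bmod M$. If the state is the halting state, $\mathtt{h}$ is appended. Otherwise the unread part becomes
\[
(\mathtt{y}\mathtt{b}^{M-1})^{\lfloor\nu/M\rfloor}\,\mathtt{z}\mathtt{b}^{(-r-2)\bmod M},
\]
beginning at phase $r+1$ modulo $M$. Every $\mathtt{y}$ and the $\mathtt{z}$ are read at this phase. Once this word has been read, the phase is $0$ again. The unread part is then $\mathtt{a}^{\nu'}\mathtt{e}$ with $\nu'=M\rho_r\lfloor\nu/M\rfloor+r\rho_r=\rho_r\nu$. The lemma follows by induction on the number of steps of $\mach$.
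\end{proof}

\subsection{An equation for a binary sequence}
Identify $\mathtt{a},\mathtt{e},\mathtt{y},\mathtt{z},\mathtt{b},\mathtt{h}$ with $0,1,2,3,4,5$, and put $N=108M$. Let $\xi_0\ldots\xi_{\kappa-1}$ be the initial word, and set
\[
\mu_k=N(k+1)+3\xi_k\quad(0\leq k<\kappa),\qquad \ell=N(\kappa+1).
\]
Define an eventually periodic binary sequence $\pi=(\pi_j)_{j\geq0}$ by
\[
\pi_j=1\iff j\equiv-1,\,2,\,5,\,8,\,11\text{ or }15\pmod N,\quad\text{or}\quad j\in\{\mu_0,\ldots,\mu_{\kappa-1}\}.
\]

Next we store the rules in a finitely supported binary sequence $u=(u_i)_{i\in\mathbb{Z}}$. Go through all pairs $(r,\tau)\in\{0,\ldots,M-1\}\times\mathcal{A}$, and for each pair go through the letters $\sigma$ of $\alpha_r(\tau)$ from left to right. For each such letter choose an integer $i\geq0$, larger than all earlier choices, with
\begin{equation}\label{eq:offset}
i\equiv3\sigma-18\tau-108r\pmod N,
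\end{equation}
and set $u_i=1$. All other entries of $u$ are zero. Choose $\Lambda\equiv108\pmod N$ larger than all the chosen $i$.

Let $s=(s_j)_{j\geq0}$ be a binary sequence. A \emph{trigger} of $s$ is an index $j\geq1$ with $s_{j-1}=s_j=1$. List the triggers as $j_0<j_1<\cdots$ and define
\begin{equation}\label{eq:Theta}
\Theta(s)_j=\pi_j+\sum_ku_{j-(\ell+6j_k+\Lambda k)},\qquad j\geq0 .
\end{equation}
Thus the $k$th trigger places a copy of $u$ at position $\ell+6j_k+\Lambda k$. Different copies do not overlap, so $\Theta(s)_j\in\{0,1,2\}$. Each copy lies strictly to the right of its trigger, so $\Theta(s)_j$ depends only on $s_0,\ldots,s_{j-1}$.

\begin{lemma}\label{lem:bits}
If $\mach$ does not halt, there is a binary sequence $s^*$ with $\Theta(s^*)=s^*$. If $\mach$ halts, there is $J$ such that every binary sequence $s$ has $s_j\neq\Theta(s)_j$ for some $j\leq J$.
\end{lemma}

\begin{proof}
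\textbf{Step 1: Laying out the trace.} Call a position \emph{active} if it is congruent modulo $N$ to one of $0,3,\ldots,15$. We extend the list $\mu_0,\ldots,\mu_{\kappa-1}$ recursively. For $k=0,1,\ldots$, as long as $\mu_k$ is defined, place a copy of $u$ at $D_k=\ell+6\mu_k+\Lambda k$. Append to the list, from left to right, the active positions at which this copy has a $1$. The list is strictly increasing, because $\mu_{\kappa-1}<\ell$ and $D_{k+1}-D_k>\Lambda$.

We claim that the list has the same length as the trace, and that
\begin{equation}\label{eq:marks}
\mu_k\equiv3\xi_k\pmod N .
\end{equation}
This holds for $k<\kappa$. If it holds for $k$, then $D_k\equiv18\xi_k+108k\pmod N$. By \eqref{eq:offset}, the entry of $u$ belonging to a letter $\sigma$ of $\alpha_r(\tau)$ lands at a position congruent to
\[
3\Big(\sigma+6\big[(\xi_k-\tau)+6(k-r)\big]\Big)\pmod{108M}.
\]
This position is active if and only if $(\xi_k-\tau)+6(k-r)\equiv0\pmod{6M}$, that is, if and only if $\tau=\xi_k$ and $r\equiv k\pmod M$. In that case it is congruent to $3\sigma$. The positions appended at stage $k$ therefore spell $\alpha_{k\bmod M}(\xi_k)$, and the claim follows by induction.

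\textbf{Step 2: The candidate solution.} Put $s^*_j=\pi_j+\sum_ku_{j-D_k}$. The copies of $u$ are disjoint, lie beyond $\mu_{\kappa-1}$, and have their non-zero entries at multiples of $3$. Hence $s_j^*\in\{0,1,2\}$, and $s^*_j=2$ exactly when a copy has a $1$ at $j\equiv15\pmod N$. By \eqref{eq:marks},
\begin{equation}\label{eq:two}
s^*_j=2\iff j=\mu_k\text{ for some $k$ with }\xi_k=\mathtt{h}.
\end{equation}
No non-zero entry of $s^*$ has index congruent to $1$ modulo $3$. Those with index congruent to $2$ modulo $3$ are exactly the entries at $-1,2,5,8,11$ modulo $N$. Consequently,
\begin{equation}\label{eq:pairs}
s^*_{j-1}\neq0\text{ and }s^*_j\neq0\iff j=\mu_k\text{ for some $k$ with }\xi_k\neq\mathtt{h}.
\end{equation}

\textbf{Step 3: The two cases.} If $\mach$ does not halt, the trace does not contain $\mathtt{h}$. By \eqref{eq:two} and \eqref{eq:pairs}, $s^*$ is binary and its triggers are the $\mu_k$. Thus $\Theta(s^*)=s^*$.

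If $\mach$ halts, let $k_0$ be the first index with $\xi_{k_0}=\mathtt{h}$, and put $J=\mu_{k_0}$. Suppose that a binary sequence $s$ satisfies $s_j=\Theta(s)_j$ for all $j\leq J$. We show by induction that $s_j=s_j^*$ for $j\leq J$. If $s$ and $s^*$ agree before $j$, then by \eqref{eq:pairs} the triggers of $s$ below $j$ are precisely the $\mu_k<j$. Only these contribute to $\Theta(s)_j$ and to $s^*_j$, so $s_j=\Theta(s)_j=s^*_j$. At $j=J$ this gives $s_J=2$, a contradiction.
\end{proof}

\subsection{The matrices}

\begin{proof}[Proof of Proposition \ref{prop:matrix}]
Let $\epsilon=1/4$, $\hat u=\sum_iu_i\epsilon^i$ and $\hat\pi=\sum_j\pi_j\epsilon^j$. Both sums are computable rational numbers in $[0,4/3]$. Define
\[
B_0=2\begin{pmatrix}\epsilon&0&0&0\\0&\epsilon^6&\epsilon^6&0\\0&0&0&0\\0&0&0&1\end{pmatrix},\quad
B_1=2\begin{pmatrix}\epsilon&0&0&0\\0&0&0&0\\0&\epsilon^6&\epsilon^{6+\Lambda}&0\\1&0&-\hat u&1\end{pmatrix},\quad
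v=\begin{pmatrix}1\\\epsilon^\ell\\0\\-\hat\pi\end{pmatrix}.
\]
These have the form \eqref{eq:blocks} and satisfy the stated bounds.

Let $w=s_0\ldots s_{m-1}$ have $k$ triggers $j_0<\cdots<j_{k-1}$. Induction on $m$ gives
\[
2^{-m}B_{s_{m-1}}\cdots B_{s_0}v=\Big(\epsilon^m,\;P_0,\;P_1,\;\sum_{j<m}s_j\epsilon^j-\hat\pi-\hat u\sum_{i<k}\epsilon^{\ell+6j_i+\Lambda i}\Big)^T.
\]
Here $P_a=\epsilon^{\ell+6m+\Lambda k}$ if $a=s_{m-1}$ and $P_a=0$ otherwise, with the convention $s_{-1}=0$. Indeed, the next letter creates a trigger exactly when it is $1$ and $P_1\neq0$, and this is the only case in which the entries $-\hat u$ and $\epsilon^{6+\Lambda}$ act.

Extend $w$ by zeros to an infinite sequence $s$. Comparison with \eqref{eq:Theta} shows that
\[
F(w)=\sum_{j\geq0}\big(s_j-\Theta(s)_j\big)\epsilon^j .
\]
The coefficients are integers of modulus at most $2$. They are not all zero, since $\Theta(s)\geq\pi$ has infinitely many non-zero entries and $s$ does not. If $j$ is the first index with $s_j\neq\Theta(s)_j$, summing the geometric tail gives
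\[
4^{-j}/3\leq|F(w)|\leq3\cdot4^{-j}.
\]
This proves (1). If $\mach$ halts, then $j\leq J$ by Lemma \ref{lem:bits}, which proves (2). If $\mach$ does not halt and $w=s_0^*\ldots s^*_{m-1}$, then $j\geq m$, because $\Theta(s)_i$ depends only on the entries before $i$. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:matrix}]
The first three coordinates of every orbit are bounded, since $\|C_a\|\leq1/2$. The fourth is $2^mF(s_0\ldots s_{m-1})$. By Proposition \ref{prop:matrix}, a bounded orbit exists if and only if $\mach$ does not halt.
\end{proof}

\section{Proofs of the Theorems on Spin Chains}\label{sec:chains}

Fix the data of Proposition \ref{prop:matrix}, and let $\mathcal{T}=\C^3\oplus\{0\}\subset\C^4$.

\subsection{Injection moduli}
For $w=s_0\ldots s_{m-1}$, define $Q_w:\C\oplus(\C^4)^m\oplus\mathcal{T}\to(\C^4)^{m+1}$ by
\begin{equation}\label{eq:Q}
Q_w(t,\varphi_0,\ldots,\varphi_m)=\big(tv-\varphi_0,\;B_{s_0}\varphi_0-\varphi_1,\;\ldots,\;B_{s_{m-1}}\varphi_{m-1}-\varphi_m\big),
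\end{equation}
where $\varphi_m\in\mathcal{T}$. The domain and the target both have dimension $4m+4$. The restriction to $\varphi_m=0$ is a rectangular truncation, in the sense of \cite{CH}, of the infinite block bidiagonal matrix attached to any continuation of $w$.

\begin{lemma}\label{lem:inj}
For every word $w$, we have $|F(w)|/100\leq\sinf(Q_w)\leq|F(w)|$.
\end{lemma}

\begin{proof}
Let $f=(f_0,\ldots,f_m)$ denote the right-hand side of \eqref{eq:Q}. Write $\varphi_k=(y_k,x_k)$ and $f_k=(g_k,\eta_k)$ in $\C^3\oplus\C$, so that $x_m=0$. Then
\[
y_0=ty^*-g_0,\qquad y_{k+1}=C_{s_k}y_k-g_{k+1},\qquad tx^*=\eta_0+x_0,
\]
and solving the remaining equations backwards from $x_m=0$ gives
\begin{equation}\label{eq:back}
x_k=\sum_{j=k}^{m-1}2^{k-j-1}\big(\eta_{j+1}-c_{s_j}^Ty_j\big).
\end{equation}
Put $\hat y_k=C_{s_{k-1}}\cdots C_{s_0}y^*$ and $\tilde y_k=y_k-t\hat y_k$. Since $\|C_a\|\leq1/2$, the $\ell^2$ norms of these sequences satisfy $|\hat y|\leq2$ and, by Young's convolution inequality, $|\tilde y|\leq2|g|$.

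By \eqref{eq:F} and \eqref{eq:blocks}, $F(w)=x^*+\sum_{j<m}2^{-j-1}c_{s_j}^T\hat y_j$. Inserting \eqref{eq:back} with $k=0$ into $tx^*=\eta_0+x_0$, we obtain
\begin{equation}\label{eq:key}
tF(w)=\eta_0+\sum_{j<m}2^{-j-1}\big(\eta_{j+1}-c_{s_j}^T\tilde y_j\big).
\end{equation}
The Cauchy--Schwarz inequality now yields
\[
|t|\,|F(w)|\leq\sqrt{4/3}\,|\eta|+\big(8/\sqrt3\big)|g|\leq5|f|.
\]
We also have $|y|\leq2|t|+2|f|$, and \eqref{eq:back} gives $|x|\leq|\eta|+4|y|$. Using $|F(w)|\leq3$,
\[
|t|+|y|+|x|\leq11|t|+11|f|\leq\frac{88\,|f|}{|F(w)|}.
\]
This is the lower bound.

For the upper bound, take $t=1$ and $y=\hat y$, and define $x$ by \eqref{eq:back} with $\eta_1=\cdots=\eta_m=0$. This input has norm at least $1$. The only non-zero entry of its image is $\eta_0$, which equals $F(w)$ by \eqref{eq:key}.
\end{proof}

\subsection{The interaction}
Split the single-site space into four orthogonal \emph{types},
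\[
\C^d=\mathcal{L}\oplus\mathcal{R}\oplus\mathcal{W}\oplus\mathcal{O}.
\]
The space $\mathcal{L}$ has basis $L_0=e_1,L_1$, and $\mathcal{R}$ has basis $R_0,R_1$. These states carry a letter. The space $\mathcal{W}=\C^4$ describes a \emph{walker}. The space $\mathcal{O}$ of \emph{blank} states has dimension $d-8$, so it is absent when $d=8$. Let $p_L,p_R,p_W,p_O$ be the corresponding projections. Let $p_v$ and $p_{\mathcal{T}}$ be the projections of $\C^d$ onto the subspaces $\C v$ and $\mathcal{T}$ of $\mathcal{W}$.

For $a\in\{0,1\}$, define
\[
V_a:\mathcal{W}\to\C^d\otimes\C^d,\qquad V_a\varphi=L_a\otimes B_a\varphi-\varphi\otimes R_a .
\]
Then $V_a^*V_a=I+B_a^*B_a$, and $\|B_a\|^2\leq1/4+16+4<21$. The projection $\Pi_a=V_a(V_a^*V_a)^{-1}V_a^*$ onto the range of $V_a$ therefore has rational entries and satisfies
\begin{equation}\label{eq:hop}
\Pi_a\leq V_aV_a^*\leq22\,\Pi_a .
\end{equation}
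The interaction is
\begin{equation}\label{eq:h}
h=\underbrace{p_L\otimes p_R+p_L\otimes p_O+p_O\otimes p_R}_{\text{penalty}}
+\underbrace{\Pi_0+\Pi_1}_{\text{hopping}}
+\underbrace{(I-p_L)\otimes p_v}_{\text{start}}
+\underbrace{p_{\mathcal{T}}\otimes(I-p_R)}_{\text{end}} .
\end{equation}
Each summand is a rational projection. Their ranges are mutually orthogonal, with one exception: on $\mathcal{W}\otimes\mathcal{W}$, the start and end terms are commuting projections with product $p_{\mathcal{T}}\otimes p_v$. Hence $0\leq h\leq2I$, and
\begin{equation}\label{eq:flat}
h^\flat=h-p_{\mathcal{T}}\otimes p_v\quad\text{is a projection with}\quad h^\flat\leq h\leq2h^\flat .
\end{equation}
Since $h(L_0\otimes L_0)=0$, the open and periodic chains are frustration-free.

\subsection{Cells and sectors}
The \emph{cell} with word $w=s_0\ldots s_{m-1}$ is the subspace of $(\C^d)^{\otimes(m+1)}$ spanned by the vectors
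\[
L_{s_0}\otimes\cdots\otimes L_{s_{k-1}}\otimes\varphi\otimes R_{s_k}\otimes\cdots\otimes R_{s_{m-1}},\qquad0\leq k\leq m,\quad\varphi\in\mathcal{W}.
\]
We identify it with $(\C^4)^{m+1}$, the $k$th component corresponding to a walker with $k$ letters on its left. The hopping terms preserve the cell. Let $K_w$ be the operator on the cell given by the sum of its $m$ hopping terms, of $p_v$ on the component $k=0$, and of $p_{\mathcal{T}}$ on the component $k=m$. We call the last two summands the start and end terms of the cell.

\begin{lemma}\label{lem:cell}
Let $c=(22\cdot10^4)^{-1}$. The least eigenvalue $e(w)$ of $K_w$ satisfies
\[
0<c\,F(w)^2\leq e(w)\leq F(w)^2 .
\]
If $K'_w$ is obtained from $K_w$ by deleting the start term, the end term, or both, then $\gamma(K'_w)\geq c\,F(w)^2$.
\end{lemma}

\begin{proof}
For $k<m$, the variable $\varphi_k$ in \eqref{eq:Q} contributes $-\varphi_k$ to component $k$ and $B_{s_k}\varphi_k$ to component $k+1$. This is the action of $V_{s_k}$ at the corresponding pair of sites. The variable $t$ contributes $tv$ to component $0$, and $\varphi_m\in\mathcal{T}$ contributes $-\varphi_m$ to component $m$. Thus $Q_wQ_w^*$ is obtained from $K_w$ by replacing each $\Pi_a$ with $V_aV_a^*$, and $p_v$ with $|v|^2p_v$. By \eqref{eq:hop} and $1\leq|v|^2\leq4$,
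\[
K_w\leq Q_wQ_w^*\leq22K_w .
\]
Since $Q_w$ is square, the least eigenvalue of $Q_wQ_w^*$ is $\sinf(Q_w)^2$. The first assertion now follows from Lemma \ref{lem:inj} and Proposition \ref{prop:matrix}(1).

Deleting the start term corresponds to restricting $Q_w$ to $t=0$, and deleting the end term corresponds to restricting it to $\varphi_m=0$. The restriction $Q'$ satisfies $K_w'\leq Q'Q'^*\leq22K_w'$ and $\sinf(Q')\geq\sinf(Q_w)$. The second assertion follows from \eqref{eq:compare}.
\end{proof}

Call a product of basis vectors \emph{legal} if no two neighbouring sites have types $\mathcal{L}\mathcal{R}$, $\mathcal{L}\mathcal{O}$ or $\mathcal{O}\mathcal{R}$, read from left to right. For the periodic chain, this includes the pair $(n,1)$.

\begin{lemma}\label{lem:sectors}
Let $A$ be $H_n$ or $H_n^{\mathrm{per}}$. The span of the illegal basis vectors is invariant under $A$, and $A\geq I$ there. The span of the legal basis vectors is an orthogonal sum of invariant \emph{sectors}. A sector is a tensor product of cells, on disjoint intervals of sites, and of fixed basis states at all other sites. On a sector, $A$ is the sum of the operators $K_w$ of its cells, each acting on its own factor, with the following exceptions for the open chain: a cell containing site $1$ has no start term, and a cell containing site $n$ has no end term.
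\end{lemma}

\begin{proof}
In a legal configuration, a maximal run of $\mathcal{L}$ sites is followed by a walker, unless it reaches the right end of the open chain or fills the ring. Likewise, a maximal run of $\mathcal{R}$ sites is preceded by a walker, unless it reaches the left end or fills the ring. Group each walker with the maximal run of $\mathcal{L}$ sites on its left and the maximal run of $\mathcal{R}$ sites on its right. This gives disjoint intervals, each carrying a word. The site to the left of such an interval is not of type $\mathcal{L}$, and the site to its right is not of type $\mathcal{R}$.

Only the hopping terms change types or move letters. They act on pairs of types $\mathcal{W}\mathcal{R}$ and $\mathcal{L}\mathcal{W}$, and every such pair lies inside one of the intervals. Whatever the position of its walker, an interval begins with type $\mathcal{L}$ or $\mathcal{W}$ and ends with type $\mathcal{W}$ or $\mathcal{R}$. Hence hopping preserves legality, the intervals, their words, and the states of all other sites. This defines the invariant sectors. Since $A$ is self-adjoint, the span of the illegal basis vectors is invariant too. On it, the penalty terms sum to at least $I$ and the other terms are positive semidefinite.

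On a sector, the penalty terms vanish. The start term in \eqref{eq:h} vanishes unless its right site is the first site of a cell. In that case $I-p_L$ acts as the identity on the left site, and what remains is $p_v$ on the component $k=0$ of that cell. In the same way, the end term reduces to $p_{\mathcal{T}}$ on the component $k=m$. These terms are absent exactly when the cell has no neighbouring site on the relevant side.
\end{proof}

\subsection{The two phases}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The interaction \eqref{eq:h} is computable from $\mach$ and has the stated algebraic properties.

\textbf{Step 1: $\mach$ halts.} Let $\delta=\inf_w|F(w)|$, which lies in $(0,3]$ by Proposition \ref{prop:matrix}. On a sector, every eigenvalue is a sum of one eigenvalue from each cell. By Lemma \ref{lem:cell}, this sum is either zero or at least $c\delta^2$. The illegal subspace contributes only eigenvalues that are at least $1$. Hence $\gamma(H_n)\geq c\delta^2$ and $\gamma(H_n^{\mathrm{per}})\geq c\delta^2$ for all $n$.

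\textbf{Step 2: $\mach$ does not halt.} Let $w_m=s_0^*\ldots s^*_{m-1}$. By Proposition \ref{prop:matrix}(3) and Lemma \ref{lem:cell},
\[
0<e(w_m)\leq9\cdot16^{-m}.
\]
Given $T,\theta>0$, fix $m$ with $e(w_m)<\theta$. For $E\in[0,T]$, put $j=\lfloor E/e(w_m)\rfloor$.

For the periodic chain with $n$ large, cover the ring by $j$ cells with word $w_m$ and one cell with word $w_{m'}$, where $m'=n-j(m+1)-1$. For the open chain, put $R_0$ at site $1$ and $L_0$ at site $n$, and cover the other sites in the same way, with $m'$ reduced by $2$. In both cases we obtain a sector in which every cell has its start and end terms. By Lemma \ref{lem:sectors}, the spectrum contains
\[
j\,e(w_m)+e(w_{m'}).
\]
Since $j\leq T/e(w_m)$, we have $m'\to\infty$ as $n\to\infty$, uniformly in $E$. For large $n$, we therefore have $0<e(w_{m'})<\theta$, while $0\leq E-je(w_m)<\theta$. The displayed eigenvalue is then within $\theta$ of $E$.
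\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
Let $d=9$, and let $o$ be the basis vector spanning $\mathcal{O}$. The operator $q_1+q_n$ preserves the illegal subspace and is a scalar on each sector, because no site of a cell is blank. Hence $H_n^{\mathrm{pin}}\geq I$, except on the sectors in which sites $1$ and $n$ are both blank. On these sectors $H_n^{\mathrm{pin}}=H_n$, every non-blank site belongs to a cell, and every cell has its start and end terms.

The only such sector without a cell is $\C\,o^{\otimes n}$, which has energy zero. On any other, the energy is at least $e(w)>0$, where $w$ is the word of one of its cells. This proves the statement about the kernel. If $\mach$ halts, then $e(w)\geq c\delta^2$ for all $w$, so the sequence is gapped. If $\mach$ does not halt, Step 2 above applies with $o$ at sites $1$ and $n$.
\end{proof}

\section{Proof of the Theorem on Classification}\label{sec:class}

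The following is Knabe's argument \cite{Knabe}, with windows cut off at the ends of the chain. We include it for completeness; see \cite{LM} for sharper criteria.

\begin{lemma}\label{lem:knabe}
Let $h\in\Omega_d\setminus\{0\}$ and $k\geq2$, and put $g_k=\min_{2\leq m\leq k+1}\gamma(H_m)$. Then
\[
\gamma(H_n)\geq\frac{kg_k-1}{k-1}\qquad\text{for all }n\geq2.
\]
\end{lemma}

\begin{proof}
Write $h_i=h_{i,i+1}$. For $j\in\mathbb{Z}$, let $A_j$ be the sum of the $h_i$ with $j\leq i<j+k$ and $1\leq i<n$. Then $\sum_jA_j=kH_n$ and $A_j^2\geq g_kA_j$. If $|i-i'|\geq2$, then $h_i$ and $h_{i'}$ commute, so $h_ih_{i'}\geq0$. Therefore
\[
kg_kH_n\leq\sum_jA_j^2=kH_n+\sum_{i\neq i'}\max\{k-|i-i'|,0\}\,h_ih_{i'}\leq kH_n+(k-1)(H_n^2-H_n).
\]
Evaluating on an eigenvector with non-zero eigenvalue gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
\textbf{Step 1: $\{\Xi_{\mathrm{gap}},\Omega_d\}\in\Sigma_1^A$.} The case $h=0$ is trivial. Otherwise, set $\Gamma_k(h)=1$ if $g_j>1/j$ for some $2\leq j\leq k$, and $\Gamma_k(h)=0$ if not. These inequalities involve only eigenvalues of finitely many rational matrices, so they can be decided exactly. If $\Gamma_k(h)=1$, the chain is gapped by Lemma \ref{lem:knabe}. Conversely, if $\inf_n\gamma(H_n)\geq\gamma_0>0$, then $\Gamma_k(h)=1$ for every $k\geq2$ with $k>1/\gamma_0$. Hence $\Gamma_k(h)$ increases to $\Xi_{\mathrm{gap}}(h)$.

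\textbf{Step 2: Completeness.} The projection $h^\flat$ in \eqref{eq:flat} lies in $\Omega_d$ and is computable from $\mach$. By \eqref{eq:flat} and \eqref{eq:compare}, its open chain is gapped if and only if that of $h$ is. By Theorem \ref{thm:main}, this happens if and only if $\mach$ halts.

\textbf{Step 3: No computable lower bound.} Suppose that $f$ is as in the statement, and choose an integer $k\geq2$ with $k>1/f(h)$. By Step 1, $\Gamma_k(h)=\Xi_{\mathrm{gap}}(h)$. This decides the problem, contradicting Step 2.
\end{proof}

\end{document}
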